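\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Supp}{supp}
\DeclareMathOperator{\fold}{fold}
\DeclareMathOperator{\KL}{KL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\dual}{\widehat{\mathbb{F}_2^n}}
\newcommand{\DT}{\mathrm{DT}_\oplus}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Near-optimal Round--Query Trade-offs for Boolean Functions\\ in terms of Fourier Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
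\maketitle

\begin{abstract}
We prove that every Boolean function of Fourier sparsity $s$ and spectral norm
$A$ can be computed in $r$ rounds, each consisting of at most
$A^{1/r}s^{o(1)}\le s^{1/(2r)+o(1)}$ parity queries. For every $r$, an iterated
address function shows that both exponents are optimal. The case $r=1$ is the
question of Fourier dimension versus sparsity. For $r\ge2$, no exponent below
$1/2$ was known, even with unlimited adaptivity. It follows that $1/(2r)$ is the
exact exponent for $r$-message communication protocols for xor functions in terms
of rank, and that with unrestricted interaction their communication complexity is
sub-polynomial in the rank. The proof transfers the identity $f^2=1$ to a
polynomial ring, where an inequality of Enflo applies.
\end{abstract}

\section{Introduction}

A central problem in the analysis of Boolean functions is to understand how
efficiently a function with few non-zero Fourier coefficients can be computed.
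Let $f:\F_2^n\to\{1,-1\}$ have the Fourier expansion
\[f(x)=\sum_{\gamma\in\dual}\widehat f(\gamma)\chi_\gamma(x).\]
Its \emph{Fourier sparsity} is the size of
$\Supp(\widehat f)=\{\gamma:\widehat f(\gamma)\ne0\}$. Its \emph{Fourier
dimension} $\dim(f)$ is the dimension of the span of this set, and its
\emph{spectral norm} is $\|\widehat f\|_1=\sum_\gamma|\widehat f(\gamma)|$. In
this article we relate these quantities to the following model.

\begin{definition}[$r$-round parity decision tree complexity]
An \emph{$r$-round parity decision tree of width $q$} queries at most $q$ parities
of its input in each of $r$ rounds. The queries of a round may depend on the
answers received in earlier rounds. We denote by $\DT^r(f)$ the least width of an
$r$-round tree whose answers always determine the value of $f$.
\end{definition}

Sanyal~\cite{san14} observed that $\DT^1(f)=\dim(f)$, and used this to show that
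$\dim(f)=O(s^{2/3})$ for functions of sparsity $s$. He later improved the bound to
\begin{equation}\label{eq:sanyal}
\DT^1(f)=O(\sqrt s\log s),
\end{equation}
which the address function matches up to the logarithm~\cite{san19}. One expects
further rounds to help a great deal. However, the best known bound on the depth of
a \emph{fully adaptive} parity decision tree is $O(\sqrt s)$. It is due to Tsang,
Wong, Xie and Zhang~\cite{tsang}, and Mande and Sanyal~\cite{ms} gave a second
proof. Our main result determines the correct exponent for every number of rounds.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, for every
Boolean function $f$ of sparsity $s$ and every $r\ge1$,
\[\DT^r(f)\ \le\ C_\epsilon\,s^{\epsilon}\,\|\widehat f\|_1^{1/r}\ \le\
C_\epsilon\,s^{\frac1{2r}+\epsilon}.\]
\end{theorem}

Thus two rounds need only $s^{1/4+o(1)}$ queries, and three need only
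$s^{1/6+o(1)}$. The matching examples are the \emph{iterated address functions}, a
form of pointer chasing. For $N$ a power of two, let $Add_{N,0}(z):=(-1)^z$ for
$z\in\F_2$, and
\[Add_{N,r}(a,y_1,\dots,y_N):=Add_{N,r-1}(y_a),\]
where $a\in\F_2^{\log N}$ is read as an element of $\{1,\dots,N\}$.

\begin{proposition}\label{prop:lower}
For $r\ge1$, the function $Add_{N,r}$ has sparsity $N^{2r}$ and spectral norm
$N^r$, and $\DT^r(Add_{N,r})\ge N$.
\end{proposition}

The interest in these questions comes largely from the log-rank conjecture of
Lov\'asz and Saks~\cite{ls}. The communication matrix of the \emph{xor function}
$f(x\oplus y)$ has rank equal to the sparsity of $f$. Two players can simulate a
parity decision tree for $f$, and Hatami, Hosseini and Lovett~\cite{hhl} showed
that this is optimal up to a polynomial. The best known bound on the communication
complexity of a matrix of rank $s$ is $O(\sqrt s)$, by Lovett~\cite{lovett} and
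Sudakov and Tomon~\cite{st}. For xor functions, better bounds were known only for
special classes, such as functions of small $\F_2$-degree~\cite{tsang,zhang}.
Hatami, Hosseini, Lovett and Ostuni~\cite{hhlo} refuted two structural conjectures
that would have improved the general bound. We obtain the following. Here the
players alternate, and the recipient of the last message gives the answer.

\begin{corollary}\label{cor:cc}
For every fixed $r$, the largest $r$-message deterministic communication
complexity of an xor function of rank at most $s$ is $s^{1/(2r)+o(1)}$. With
unrestricted interaction, the communication complexity of such a function, and the
parity decision tree depth of the underlying $f$, are $s^{o(1)}$.
\end{corollary}

As in~\cite{san14}, our trees are assembled from affine subspaces on which the
function is constant. Let $T(s)$ be the least integer such that every Boolean
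function of sparsity at most $s$ is constant on some affine subspace of
co-dimension at most $T(s)$. Tsang et al.\ proved that $T(s)=O(\sqrt s)$. This is
too weak for our purpose as soon as $r\ge2$, and most of our work goes into the
following replacement.

\begin{lemma}\label{lem:set}
For every $\epsilon>0$, $T(s)=O_\epsilon(s^\epsilon)$.
\end{lemma}

The log-rank conjecture for xor functions is equivalent to a much stronger
statement.

\begin{conjecture}[Tsang et al.~\cite{tsang}, in the form stated in~\cite{san14}]
\label{conj:tsang}
$T(s)$ is bounded by a polynomial in $\log s$.
\end{conjecture}

We do not prove this conjecture, and we make no attempt to quantify the $o(1)$
terms above. The conjecture would remove the remaining slack in
Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:cond}
If Conjecture~\ref{conj:tsang} holds, then
$\DT^r(f)=O\big(\|\widehat f\|_1^{1/r}\log^c(2s)\big)$ for an absolute constant
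$c$, uniformly in $r$.
\end{theorem}

\paragraph{Proof Idea:}
Each round is built by a variant of the procedure of~\cite{san14}. While some
restriction of $f$ has large spectral norm, we find parities that make this
restriction constant and add them to the round. Sanyal measures progress by
counting the cosets that meet the Fourier support. We use instead the entropy of
the coset of a character drawn with probability proportional to $|\widehat f|$.
This shows that $O(K\,T(s)\log s)$ non-adaptive queries divide the spectral norm
of the non-constant part of $f$ by $K$, whatever the answers are.

For Lemma~\ref{lem:set} we follow Shpilka, Tal and Volk~\cite{stv} and Tsang et
al.~\cite{tsang} in repeatedly shrinking the spectral norm. For this we need a
subspace of small dimension modulo which a constant fraction of the spectrum
collides. Suppose that there is none. Draw $k$ characters with probability
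proportional to $|\widehat f|$, and consider the distribution $P$ of one of them
conditioned on their sum. For a suitable $k$, two of the characters are nearly
independent under this conditioning. The identity $f^2=1$ then says that $P$,
equipped with the signs of $\widehat f$, has a convolution square close to zero.
Next we show that $P$ lies mostly in a subspace of dimension $O(k)$, and that
this subspace changes little when one character is removed from the sum. These
small changes supply coordinates in which a typical character has bounded weight
and two typical characters have disjoint supports. In these coordinates the
characters multiply like ordinary monomials. But a theorem of Enflo~\cite{enflo}
says that a polynomial with substantial mass in bounded degree cannot have a
square close to zero.

Some ingredients are familiar from other settings. The entropy of a step of a
random walk given its endpoint is a tool of Kaimanovich and Vershik~\cite{kv}, and
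conditioning on sums is central to the work of Gowers, Green, Manners and
Tao~\cite{ggmt}. Our use of a moment inequality to bound a dimension is in the
spirit of Chang's lemma~\cite{chang}.

\section{Preliminaries}

We write $\dual$ for the space of linear forms on $\F_2^n$, and
$\chi_\gamma=(-1)^\gamma$. For functions $u,v$ on $\dual$, let
$(u*v)(\alpha)=\sum_{\gamma+\delta=\alpha}u(\gamma)v(\delta)$. For Boolean $f$, the
identity $f^2=1$ reads
\begin{equation}\label{eq:bool}
\sum_\gamma\widehat f(\gamma)^2=1,\qquad
(\widehat f*\widehat f)(\alpha)=0\quad\text{for all }\alpha\ne0.
\end{equation}
By the Cauchy--Schwarz inequality, $1\le\|\widehat f\|_1\le\sqrt s$.

Let $H$ be a subspace of $\dual$, and let $H^\perp\subseteq\F_2^n$ be its
annihilator. For a coset $C$ of $H$, put
$f_C:=\sum_{\gamma\in C}\widehat f(\gamma)\chi_\gamma$. The characters of $H^\perp$
are indexed by these cosets, which gives the following.

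\begin{observation}\label{obs:restrict}
The restriction of $f$ to $x+H^\perp$, viewed as the function $v\mapsto f(x+v)$ on
$H^\perp$, has Fourier coefficients $f_C(x)$. Each $|f_C|$ is constant on
$x+H^\perp$. Restriction increases neither the sparsity nor the spectral norm.
\end{observation}

We use $\log$ for the base two logarithm. The entropy $\Ent$ and the relative
entropy $\KL$ are taken with natural logarithms. For distributions $P,Q$ and any
event $E$,
\begin{equation}\label{eq:kl}
\|P-Q\|_1\le\sqrt{2\KL(Q\|P)},\qquad
\Big(\sqrt{P(E)}-\sqrt{Q(E)}\Big)^2\le\KL(Q\|P).
\end{equation}
The first is Pinsker's inequality. The second follows from the standard bound
$\|\sqrt P-\sqrt Q\|_2^2\le\KL(Q\|P)$ and the triangle inequality. We also need
four known results.

\begin{theorem}[{\cite[Lemma~30]{tsang}}]\label{thm:tsang}
A Boolean function of spectral norm $A$ is constant on some affine subspace of
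co-dimension $O(A)$.
\end{theorem}

\begin{theorem}[Edmonds~\cite{edmonds}]\label{thm:edmonds}
Let $a$ be a non-negative function on a finite vector space, such that
$\sum_{v\in W}a(v)\le\dim W$ for every subspace $W$. Then there is a random
linearly independent set $B$ with $\Pr[v\in B]=a(v)$ for all $v$.
\end{theorem}

\begin{theorem}[Khintchine's inequality]\label{thm:khin}
If $B$ is a linearly independent set of linear forms and $m\ge1$, then
$\big(\E_x|\sum_{v\in B}\chi_v(x)|^m\big)^{1/m}\le\sqrt{m|B|}$.
\end{theorem}

For a real polynomial $p$ in formal commuting variables, let $|p|_1$ be the sum of
the absolute values of its coefficients. Let $p_i$ be its homogeneous part of
degree $i$.

\begin{theorem}[Enflo~\cite{enflo}; see also~\cite{bbem}]\label{thm:enflo}
For all $i,j\ge0$ there is $\kappa(i,j)>0$, independent of the number of
variables, such that $|pq|_1\ge\kappa(i,j)\,|p|_1|q|_1$ whenever $p$ and $q$ are
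homogeneous of degrees $i$ and $j$.
\end{theorem}

We shall use Enflo's theorem in the following form. The deduction is included for
completeness.

\begin{proposition}\label{prop:enflo}
For every integer $w\ge0$ there is $c(w)>0$ such that $|p^2|_1\ge c(w)$ whenever
$|p|_1\le1$ and $\sum_{i\le w}|p_i|_1\ge1/2$.
\end{proposition}
\begin{proof}
Let $\kappa=\min_{i\le w}\kappa(i,i)\le1$. Put $\theta_w=1/(2w+2)$ and
$\theta_{i-1}=\kappa\theta_i^2/4$ for $i=w,\dots,0$. Some $i\le w$ has
$|p_i|_1\ge\theta_w\ge\theta_i$. Take the least $i$ with $|p_i|_1\ge\theta_i$. The
degree $2i$ part of $p^2$ is $p_i^2+2\sum_{j<i}p_jp_{2i-j}$, and
$|p_j|_1\le\theta_{i-1}$ for $j<i$. Its norm is therefore at least
$\kappa\theta_i^2-2\theta_{i-1}\ge\kappa\theta_0^2/2$.
\end{proof}

\section{Upper Bounding the Co-dimension of a Constant Restriction}

In this section we prove Lemma~\ref{lem:set}. Let $f$ be a Boolean function of
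sparsity $s\ge2$ and spectral norm $A$. Let $\pi(\gamma):=|\widehat f(\gamma)|/A$,
and let $\sigma(\gamma)$ be the sign of $\widehat f(\gamma)$.

\begin{definition}
A subspace $H$ of $\dual$ \emph{folds} $\gamma$ if there is $\delta\in\gamma+H$
with $\delta\ne\gamma$ and $\pi(\delta)\ge\pi(\gamma)$. We write $\fold(H)$ for the
probability under $\pi$ that $H$ folds $\gamma$.
\end{definition}

Our aim is to find $H$ of small dimension with $\fold(H)\ge1/100$. The candidates
are of the following kind. For a distribution $P$ on $\dual$ and $\lambda>0$, let
$U_\lambda(P)$ be a subspace $U$ that maximizes $P(U)-\lambda\dim U$, with ties
broken by a fixed rule. Comparing with other subspaces gives the following.

\begin{observation}\label{obs:core}
The subspace $U=U_\lambda(P)$ has dimension at most $1/\lambda$. For subspaces
$W\supseteq U\supseteq W'$,
\[P(W\setminus U)\le\lambda\dim(W/U),\qquad P(U\setminus W')\ge\lambda\dim(U/W').\]
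\end{observation}

Fix an integer $D\ge1$. Let $\gamma_1,\gamma_2,\dots$ be independent samples from
$\pi$, and let $X_j:=\gamma_1+\dots+\gamma_j$. We first choose a good number of
samples.

\begin{lemma}\label{lem:scale}
There is an integer $k\ge2$ with $s^{1/D}\le k\le2s^{2/D}$ such that
\begin{align}
\Ent(\gamma_2\mid X_k)-\Ent(\gamma_2\mid X_k,\gamma_1)&\le2D/k,\label{eq:pair}\\
k\,\Ent(\gamma_1\mid X_k)-\Ent(\gamma_1,\dots,\gamma_k\mid X_k)&\le Dk.\label{eq:total}
\end{align}
\end{lemma}
\begin{proof}
Let $h(j)=\Ent(\gamma_1\mid X_j)\in[0,\ln s]$ and $K=\lceil s^{2/D}\rceil$. Choose
$k\in\{1,\dots,K\}$ minimizing $h(k)-D\ln k$. Then
\[-D\ln k\le h(k)-D\ln k\le h(K)-D\ln K\le-\ln s,\]
so $k\ge s^{1/D}>1$. Also $h(k)-h(j)\le D\ln(k/j)$ for $1\le j\le k$. By
independence,
\[\Ent(\gamma_{i+1}\mid X_k,\gamma_1,\dots,\gamma_i)=h(k-i)\qquad(0\le i<k).\]
So the left side of~\eqref{eq:pair} is $h(k)-h(k-1)\le D/(k-1)\le2D/k$. By the
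chain rule, the left side of~\eqref{eq:total} is
$\sum_{j=1}^k(h(k)-h(j))\le D\ln(k^k/k!)\le Dk$.
\end{proof}

Notation: Fix this $k$ and write $X=X_k$. Let $P_x$ be the distribution of
$\gamma_1$ given $X=x$, and let $Q_y$ be the distribution of $\gamma_1$ given
$X_{k-1}=y$. Here $x,y\in\dual$ range over values of positive probability. Put
\[R:=e^{100(D+1)},\qquad\lambda:=\frac1{kR^2},\qquad
U_x:=U_\lambda(P_x),\qquad V_y:=U_{\lambda/4}(Q_y),\]
and let $m_x(\gamma):=\sigma(\gamma)P_x(\gamma)$.

The next lemma is where we use that $f$ is Boolean.

\begin{lemma}\label{lem:square}
$\E\,\|m_X*m_X\|_1\le A^{-2}+2\sqrt{D/k}$.
\end{lemma}
\begin{proof}
The joint distribution of $(\gamma_1,\gamma_2)$ given $X=x$ is
\[J_x(\gamma,\delta)=\pi(\gamma)\pi(\delta)\,
\frac{\Pr[X_{k-2}=x+\gamma+\delta]}{\Pr[X=x]}.\]
The fraction depends on $(\gamma,\delta)$ only through $\gamma+\delta$. So
by~\eqref{eq:bool}, the sum
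$\sum_{\gamma+\delta=\alpha}\sigma(\gamma)\sigma(\delta)J_x(\gamma,\delta)$
vanishes for $\alpha\ne0$. For $\alpha=0$ it equals
$\Pr[\gamma_1=\gamma_2\mid X=x]$. Hence
\[\|m_x*m_x\|_1\le\Pr[\gamma_1=\gamma_2\mid X=x]+\|J_x-P_x\otimes P_x\|_1.\]
The first term has mean $\sum_\gamma\pi(\gamma)^2=A^{-2}$. The mean of
$\KL(J_X\|P_X\otimes P_X)$ is the left side of~\eqref{eq:pair}. By~\eqref{eq:kl}
and concavity, the second term therefore has mean at most $2\sqrt{D/k}$.
\end{proof}

We now show that $P_X$ lies mostly in $U_X$, which has dimension at most $kR^2$.

\begin{lemma}\label{lem:mass}
$\Pr[\gamma_1\notin U_X]\le1/100$.
\end{lemma}
\begin{proof}
Fix $x$, and write $P=P_x$ and $U=U_x$. Define a measure $\nu$ on $\dual/U$ by
$\nu(C)=P(C)$ for each coset $C\ne U$, and $\nu(U)=0$. By
Observation~\ref{obs:core}, Theorem~\ref{thm:edmonds} applies to $\nu/\lambda$. It
gives a random linearly independent set $B\subseteq\dual/U$ with
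$\E|B|\le1/\lambda$. Regard the elements of $\dual/U$ as linear forms on
$U^\perp$, and let
\[\phi:=\sum_v\nu(v)\chi_v=\lambda\,\E_B\sum_{v\in B}\chi_v.\]
For $1\le m\le k$, the triangle inequality and Theorem~\ref{thm:khin} give
\[\big(\E|\phi|^m\big)^{1/m}\le\lambda\,\E_B\sqrt{m|B|}\le\sqrt{m\lambda}\le1/R.\]
The values of the convolution power $\nu^{*m}$ are the Fourier coefficients of
$\phi^m$. So they are all at most $R^{-m}$. This also holds for $m=0$.

For a tuple $\vec\delta=(\delta_1,\dots,\delta_k)$, let $e(\vec\delta)$ be the
number of its entries outside $U$. Grouping tuples by the set $I$ of positions of
these entries, we get
\[\sum_{\delta_1+\dots+\delta_k=x}R^{e(\vec\delta)}P^{\otimes k}(\vec\delta)
\le\sum_{I\subseteq[k]}R^{|I|}\,\nu^{*|I|}(x+U)\le2^k.\]
Let $\mu_x$ be the distribution of $(\gamma_1,\dots,\gamma_k)$ given $X=x$. It is
supported on tuples with sum $x$, and all its marginals equal $P$. By Jensen's
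inequality,
\[k\,(1-P(U))\ln R-\KL(\mu_x\|P^{\otimes k})
=\E_{\vec\delta\sim\mu_x}\ln
\frac{R^{e(\vec\delta)}P^{\otimes k}(\vec\delta)}{\mu_x(\vec\delta)}\le k\ln2.\]
Now average over $x$. The mean of $\KL(\mu_X\|P_X^{\otimes k})$ is the left side
of~\eqref{eq:total}. Hence $\Pr[\gamma_1\notin U_X]\le(D+1)/\ln R=1/100$.
\end{proof}

Removing one sample from the sum costs $U_X$ only $O(D/k)$ of its mass.

\begin{lemma}\label{lem:stable}
$\E\,P_X(U_X\setminus V_{X+\gamma_1})\le8D/k$.
\end{lemma}
\begin{proof}
Let $P,Q$ be any distributions, and let $U=U_\lambda(P)$ and
$V=U_{\lambda/4}(Q)$. Put $d=\dim(U/(U\cap V))=\dim((U+V)/V)$. By
Observation~\ref{obs:core},
\[P(U\setminus V)\ge\lambda d,\qquad
Q(U\setminus V)\le Q\big((U+V)\setminus V\big)\le\lambda d/4.\]
So $Q(U\setminus V)\le P(U\setminus V)/4$, and~\eqref{eq:kl} gives
$P(U\setminus V)\le4\KL(Q\|P)$.

Given $X$ and $\gamma_1$, the sample $\gamma_2$ has distribution $Q_{X+\gamma_1}$.
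Thus $\E\,\KL(Q_{X+\gamma_1}\|P_X)$ is the left side of~\eqref{eq:pair}, and the
lemma follows.
\end{proof}

We can now find the folding subspace.

\begin{lemma}\label{lem:fold}
For every $D$ there is $A_0(D)$ with the following property. If $A\ge A_0(D)$,
then some subspace $H$ of dimension at most $8R^2s^{2/D}$ has
$\fold(H)\ge1/100$.
\end{lemma}
\begin{proof}
Each $V_y$ has dimension at most $4/\lambda\le8R^2s^{2/D}$. Suppose that
$\fold(V_y)<1/100$ for all $y$. We show that $A$ is then bounded in terms of $D$.

\medskip\noindent\emph{Fixing the sum.}
Let $q=800D/k$. Call $\gamma\in\Supp(P_x)$ \emph{good for $x$} if
\[\gamma\in U_x,\qquad P_x(U_x\setminus V_{x+\gamma})\le q,\qquad
\text{and } V_{x+\gamma}\text{ does not fold }\gamma.\]
For the pair $(X,\gamma_1)$, each condition fails with probability at most
$1/100$. For the first this is Lemma~\ref{lem:mass}. For the second it follows
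from Lemma~\ref{lem:stable} and Markov's inequality. For the third it holds
because $X+\gamma_1=\gamma_2+\dots+\gamma_k$ is independent of $\gamma_1$. So with
probability at least $7/10$ over $X$, the good elements have $P_X$-mass at least
$9/10$. By Lemma~\ref{lem:square} and Markov's inequality, we can fix such a value
$x$ which also satisfies
\[\|m_x*m_x\|_1\le2A^{-2}+4\sqrt{D/k}.\]
Write $P,U,m$ for $P_x,U_x,m_x$, and let $u=m\mathbf 1_U$. We have
$(m*m)\mathbf 1_U=\sum_C(m\mathbf 1_C)*(m\mathbf 1_C)$, where $C$ runs over the
cosets of $U$. For $C\ne U$, Observation~\ref{obs:core} applied to the subspace
$U\cup C$ gives $P(C)\le\lambda$. Therefore
\begin{equation}\label{eq:usquare}
\|u*u\|_1\le\|m*m\|_1+\sum_{C\ne U}P(C)^2\le2A^{-2}+4\sqrt{D/k}+1/k.
\end{equation}

\noindent\emph{Turning characters into monomials.}
Start with $U$, and keep intersecting with subspaces $V_{x+\gamma}$, $\gamma$ good,
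as long as one of them lowers the dimension. This selects subspaces
$W_1,\dots,W_t$, with $t\le\dim U\le kR^2$, such that
\begin{equation}\label{eq:intersect}
U\cap W_1\cap\dots\cap W_t\subseteq V_{x+\gamma}\qquad\text{for every good }\gamma.
\end{equation}
Each of them satisfies $P(U\setminus W_i)\le q$. Introduce a formal variable
$z_{i,C}$ for each $i$ and each coset $C\ne W_i$ of $W_i$. Define
\[M(\alpha):=\prod_{i:\,\alpha\notin W_i}z_{i,\,\alpha+W_i}\quad(\alpha\in U),
\qquad p:=\sum_{\gamma\in U}u(\gamma)M(\gamma).\]
Clearly $|p|_1\le1$.

\medskip\noindent\emph{The polynomial $p$ has large mass in bounded degree.}
Suppose that distinct good $\gamma,\delta$ have $M(\gamma)=M(\delta)$, and say
$\pi(\delta)\ge\pi(\gamma)$. Then $\gamma+\delta$ lies in $U$ and in every $W_i$,
and hence in $V_{x+\gamma}$ by~\eqref{eq:intersect}. So $V_{x+\gamma}$ folds
$\gamma$, which is impossible for a good element. Thus $M$ is injective on the
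good elements. Moreover,
\[\sum_{\gamma\in U}P(\gamma)\deg M(\gamma)=\sum_{i=1}^tP(U\setminus W_i)
\le tq\le800DR^2.\]
Let $w=\lceil8000DR^2\rceil$, which depends only on $D$. The elements of $U$ with
$\deg M(\gamma)>w$ have mass at most $1/10$. So the good elements of degree at
most $w$ have mass at least $8/10$, and they contribute distinct monomials to $p$.
All other elements together have mass at most $2/10$. Hence
$\sum_{i\le w}|p_i|_1\ge6/10$, and Proposition~\ref{prop:enflo} gives
$|p^2|_1\ge c(w)$.

\medskip\noindent\emph{The square of $p$ is small.}
Let $\gamma,\delta\in U$. If each $W_i$ contains at least one of them, then
$M(\gamma)M(\delta)=M(\gamma+\delta)$. The remaining pairs in $U\times U$ have
$P\otimes P$-mass at most $tq^2$. Therefore
\[\Big|\,p^2-\sum_{\alpha\in U}(u*u)(\alpha)M(\alpha)\Big|_1\le2tq^2.\]
Together with~\eqref{eq:usquare}, this gives
\[c(w)\le|p^2|_1\le\frac2{A^2}+4\sqrt{\frac Dk}+\frac{1+2(800DR)^2}k.\]
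The numbers $R$ and $c(w)>0$ depend only on $D$, while $k\ge s^{1/D}\ge A^{2/D}$.
So the inequality fails once $A$ is large enough in terms of $D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:set}]
Fix $D$ with $2/D<\epsilon$. Suppose that $A\ge A_0(D)$, and take $H$ from
Lemma~\ref{lem:fold}. For a coset $C$ of $H$, let $a_C$ be the largest of the
numbers $|\widehat f(\gamma)|$, $\gamma\in C$, and let $b_C$ be the sum of the
others. A largest element is folded only if there is a tie, in which case
$a_C\le b_C$. So the folded elements of $C$ have total weight at most $2b_C$, and
$\sum_Cb_C\ge A/200$. For a uniformly random $v\in\F_2^n$,
\[\E_v\sum_C|f_C(v)|\le\sum_C\Big(\sum_{\gamma\in C}\widehat f(\gamma)^2\Big)^{1/2}
\le\sum_C\sqrt{a_C(a_C+b_C)}\le\sum_C\Big(a_C+\frac{b_C}2\Big)
\le\Big(1-\frac1{400}\Big)A.\]
By Observation~\ref{obs:restrict}, some restriction of co-dimension
$O_D(s^{2/D})$ has spectral norm at most $(1-1/400)A$ and sparsity at most $s$.
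After $O(\log s)$ such steps the norm is below $A_0(D)$. Then
Theorem~\ref{thm:tsang} makes the function constant with $O_D(1)$ further
constraints. The total co-dimension is $O_D(s^{2/D}\log s)=O_\epsilon(s^\epsilon)$.
\end{proof}

\section{Upper Bounding $r$-round Parity Decision Tree Complexity}

For a Boolean function $g$, let $B(g):=\sum_{\gamma\ne0}|\widehat g(\gamma)|$. Two
values of $g$ differ by at most $2B(g)$, so we have the following.

\begin{observation}\label{obs:const}
If $B(g)<1$, then $g$ is constant.
\end{observation}

The procedure below chooses the queries for a single round. When it ends, every
possible sequence of answers leaves a restriction $g$ with $B(g)<\tau$.

\begin{itemize}
\item[] $\textsc{One-round}_\tau(f)$
\item[] Input: a non-constant Boolean function $f$ of sparsity at most $s$.
Parameter: $\tau>0$.
\begin{enumerate}
\item Set $H\gets\{0\}$.
\item While the restriction $g$ of $f$ to some coset of $H^\perp$ has
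$B(g)\ge\tau$, do
\begin{enumerate}
\item Inside this coset, choose an affine subspace $x+(H')^\perp$ on which $f$ is
constant, with $H'\supseteq H$ and $\dim H'\le\dim H+T(s)$.
\item Set $H\gets H'$.
\end{enumerate}
\item Query a basis of $H$.
\end{enumerate}
\end{itemize}

\begin{lemma}\label{lem:round}
$\textsc{One-round}_\tau(f)$ makes at most
$\dfrac{4B(f)}\tau\,T(s)\log(s+1)$ queries.
\end{lemma}
\begin{proof}
Write $B=B(f)$. Define a distribution $\rho$ on $\dual$ by $\rho(0)=1/2$ and
$\rho(\gamma)=|\widehat f(\gamma)|/(2B)$ for $\gamma\ne0$. Let
\[\Phi(H):=\sum_{C\in\dual/H}\rho(C)\log\frac1{\rho(C)}\ \in\ [0,\log(s+1)].\]
It suffices to show that each iteration decreases $\Phi$ by at least $\tau/(4B)$.

Let $g,H,H',x$ be as in the iteration. Inside each coset $C'$ of $H'$, mark one
coset of $H$ of largest $\rho$-mass. In $H'$ itself we mark $H$, which is allowed
since $\rho(H)\ge1/2$. An unmarked coset $C\subseteq C'$ has
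$\rho(C')\ge2\rho(C)$. It does not contain $0$, so also
$\rho(C)\ge|f_C(x)|/(2B)$. Hence
\[\Phi(H)-\Phi(H')=\sum_{C'}\sum_{C\subseteq C'}\rho(C)\log\frac{\rho(C')}{\rho(C)}
\ge\frac1{2B}\sum_{C\text{ unmarked}}|f_C(x)|.\]
Since $f$ is constant on $x+(H')^\perp$, Observation~\ref{obs:restrict} gives
$\sum_{C\subseteq C'}f_C(x)=f_{C'}(x)=0$ for every $C'\ne H'$. In such a $C'$, the
unmarked cosets thus carry at least half of $\sum_{C\subseteq C'}|f_C(x)|$. In
$H'$, every coset other than $H$ is unmarked. Therefore
\[\Phi(H)-\Phi(H')\ge\frac1{4B}\sum_{C\ne H}|f_C(x)|=\frac{B(g)}{4B}
\ge\frac\tau{4B}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cond}]
Let $A=\|\widehat f\|_1$ and $\tau_j=A^{1-j/r}$. In round $j=1,\dots,r$, run
$\textsc{One-round}_{\tau_j}$ on the restriction $g$ of $f$ determined by the
earlier answers, unless $g$ is already constant. This restriction has sparsity at
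most $s$, and $B(g)\le\tau_{j-1}$. Since $\tau_r=1$, the restriction left after
round $r$ is constant by Observation~\ref{obs:const}. Lemma~\ref{lem:round} gives
\[\DT^r(f)\le4\,A^{1/r}\,T(s)\log(s+1).\]
Theorem~\ref{thm:main} follows from Lemma~\ref{lem:set}, applied with
$\epsilon/2$, and from $A\le\sqrt s$. Theorem~\ref{thm:cond} follows by using
Conjecture~\ref{conj:tsang} instead.
\end{proof}

\section{Lower Bounding $r$-round Complexity}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We have $Add_{N,r}=\sum_{i=1}^N\mathbf 1[a=i]\,Add_{N,r-1}(y_i)$. Each indicator
has sparsity $N$ and spectral norm $1$. By induction $Add_{N,r-1}$ has mean zero,
so the $N$ summands have disjoint Fourier supports. Thus each level multiplies the
sparsity by $N^2$ and the spectral norm by $N$.

We show by induction that no $r$-round tree of width less than $N$ computes
$Add_{N,r}$. For $r=0$ this holds because the function is not constant. For
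$r\ge1$, suppose that such a tree exists. Delete the address variables from its
first-round queries, and let $H$ be the span of the resulting forms. Since
$\dim H<N$, there is an $i$ such that no non-zero form in $H$ depends on the block
$y_i$ alone. Equivalently, the projection $(y_1,\dots,y_N)\mapsto y_i$ is
surjective on $H^\perp$. Let $L$ be a linear right inverse of it, with values in
$H^\perp$. All the inputs $(i,L(y))$ give the same first-round answers, and
$Add_{N,r}(i,L(y))=Add_{N,r-1}(y)$. Every later query is an affine function of
$y$. So the remaining $r-1$ rounds compute $Add_{N,r-1}$ with width less than $N$,
a contradiction.
\end{proof}

For communication we use the round elimination lemma of Sen and
Venkatesh~\cite{sv}. Given a two-party problem $G(x,y)$, let $G^{(N)}$ be the
problem of computing $G(x_i,y)$ when Alice holds $x_1,\dots,x_N$ and Bob holds
$i,y,x_1,\dots,x_{i-1}$. Suppose that $G^{(N)}$ has a public-coin protocol with
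error less than $\delta$, in which Alice starts and the messages have lengths
$l_1,\dots,l_t$. The lemma states that $G$ then has one in which Bob starts, the
messages have lengths $l_2,\dots,l_t$, and the error is less than
$\delta+\frac12\sqrt{2l_1\ln2/N}$.

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
A query $\gamma(x\oplus y)$ is the sum of the two shares $\gamma(x)$ and
$\gamma(y)$. To simulate an $r$-round tree, let the $j$-th message consist of the
sender's shares of the queries of rounds $j-1$ and $j$. By induction its recipient
knows all answers up to round $j$, and hence the queries of round $j+1$. So $r$
messages of at most $2\DT^r(f)$ bits each suffice. Theorem~\ref{thm:main} now
gives the upper bound for fixed $r$. Taking $r=\lceil1/\epsilon\rceil$ gives depth
and communication $O_\epsilon(s^{2\epsilon})$ for every $\epsilon>0$.

For the lower bound, let $N$ be the largest power of two with $N^{2r}\le s$, and
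let $G_r$ be the xor function of $Add_{N,r}$. A protocol for $G_r$ solves
$G_{r-1}^{(N)}$: Alice uses the input $(0,x_1,\dots,x_N)$, and Bob uses
$(i,y,\dots,y)$. The same holds with the players exchanged. Start from an
error-free $r$-message protocol of cost $l$, and eliminate all $r$ messages. This
gives a protocol with no communication for the xor of two bits, and such a
protocol has error at least $1/2$. Hence $r\sqrt{2l\ln2/N}\ge1$, that is,
$l=\Omega(s^{1/(2r)}/r^2)$.
\end{proof}

\end{document}
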